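\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\br}{\pmb{r}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal vertex degree of triangulated 3-manifolds]{The optimal vertex degree of triangulated 3-manifolds and the combinatorial Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ge and Hua found that the hyperbolic combinatorial Yamabe flow changes its behavior when the number of tetrahedra at each vertex passes from 22 to 23. We show that this threshold is a topological one. Every closed orientable 3-manifold has a triangulation with exactly 24 tetrahedra at each vertex. If it has one with at most 22 tetrahedra at each vertex, then it admits a Riemannian metric of positive scalar curvature. As these numbers are always even, 24 is the best possible universal bound. It follows that a closed aspherical 3-manifold cannot be triangulated with fewer than 15 vertices, which proves the conjecture that the 15-vertex 3-torus of K\"uhnel and Lassmann is vertex-minimal. We also show that above the threshold the ball packing of zero curvature is always real.
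\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston's circle packings \cite{T} and the flow of Chow and Luo \cite{CL} turn the combinatorics of a triangulated surface into a metric of constant curvature. In dimension three, Cooper and Rivin \cite{CR} introduced ball packings and their combinatorial scalar curvature, Glickenstein \cite{G} defined the corresponding Yamabe flow, and Xu \cite{Xu} proved global rigidity. Under assumptions on the number of tetrahedra at each vertex, the flow was analyzed by Ge, Jiang and Shen \cite{GJS} in Euclidean background geometry and by Ge and Hua \cite{GH} in hyperbolic background geometry. Here we ask what such assumptions say about the manifold.

Throughout, $M$ is a closed connected 3-manifold and $\T$ is a simplicial triangulation of $M$ with vertex set $\T_0$. The \emph{tetra-degree} $d_i$ is the number of tetrahedra containing the vertex $i$, and $\T$ is \emph{tetra-regular} if all $d_i$ are equal. The link of $i$ is a 2-sphere, so a vertex with $k$ neighbors has $d_i=2k-4$. In particular $d_i$ is even, and the values 22 and 24 correspond to 13 and 14 neighbors.

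A \emph{ball packing} is a map $\br:\T_0\to(0,\infty)$; it gives the edge $\{ij\}$ the length $r_i+r_j$. In a given background geometry it is \emph{real} if these lengths make all tetrahedra non-degenerate, and \emph{virtual} otherwise. The curvature $K_i$ of a real packing is $4\pi$ minus the sum of the solid angles at $i$. It has a continuous extension $\wt K_i$ to all packings. The hyperbolic combinatorial Yamabe problem asks for a real hyperbolic packing with $K=0$, and the associated extended flow is
\begin{equation}\label{flow}
\frac{dr_i}{dt}=-\wt K_i\sinh r_i,\qquad i\in\T_0 .
\end{equation}
Ge and Hua proved that $\wt K=0$ has a real or virtual solution if all $d_i\ge 23$, and that it has none if all $d_i\le22$. The threshold comes from the solid angle of the regular Euclidean tetrahedron,
\[
\alpha:=3\arccos\tfrac13-\pi,\qquad 4\pi/\alpha\approx22.79 .
\]

\begin{problem}\label{prob}
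Which 3-manifolds have triangulations on either side of this threshold? What is the least $d$ such that every closed orientable 3-manifold has a triangulation with all $d_i\le d$?
\end{problem}

Cooper and Thurston \cite{CT} triangulated all closed orientable 3-manifolds using five vertex links, the largest of which has 60 triangles. Brady, McCammond and Meier \cite{BMM} showed that edge valences 4, 5 and 6 suffice. Walkup's neighborly triangulations \cite{W} are tetra-regular, but their degree depends on the manifold. In the other direction, Luo and Stong \cite{LS} classified the manifolds having a triangulation of average edge valence less than $9/2$. Kusner \cite{Ku} proved that the cells of a periodic minimal foam in $\R^3$ have on average at least $2+2\pi/\alpha\approx13.4$ faces; this is the same threshold, under a geometric hypothesis.

Our first theorem says that the smallest degree above the threshold puts no restriction on the topology.

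\begin{theorem}\label{thm:24}
Every closed orientable 3-manifold has a triangulation with
\[
d_i=24,\qquad\forall\, i\in\T_0 .
\]
It can be chosen with $n^3$ vertices for any sufficiently large $n$, with all edge valences in $\{4,5,6\}$, and with each vertex link isomorphic to one of two fixed triangulations of $S^2$.
\end{theorem}

Below the threshold the topology is severely restricted.

\begin{theorem}\label{thm:22}
Let $M$ be a closed orientable 3-manifold having a triangulation with
\[
d_i\le22,\qquad\forall\, i\in\T_0 .
\]
Then $M$ is a connected sum of spherical space forms and copies of $S^2\times S^1$. Equivalently, $M$ admits a Riemannian metric of positive scalar curvature.
\end{theorem}

No bound on individual edge curvatures is assumed in Theorem~\ref{thm:22}: an edge may lie in as many as 12 tetrahedra. Let $d(M)$ be the minimum of $\max_i d_i$ over all triangulations of $M$. The two theorems give the number asked for in Problem~\ref{prob}.

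\begin{corollary}\label{cor:optimal}
Every closed orientable 3-manifold satisfies $d(M)\le24$. Equality holds whenever $M$ has an aspherical prime summand, in particular for all flat and all hyperbolic manifolds.
\end{corollary}

K\"uhnel and Lassmann \cite{KL} found a triangulation of the 3-torus with 15 vertices, which has been conjectured to be vertex-minimal; see \cite{Lu,LSS}. Recently Lim \cite{Lim} excluded 13 vertices. Theorem~\ref{thm:22} settles the conjecture.

\begin{corollary}\label{cor:15}
Every triangulation of a closed aspherical 3-manifold, orientable or not, has at least 15 vertices. The minimal number of vertices of a triangulated 3-torus is exactly 15.
\end{corollary}

Finally we return to ball packings. The existence theorem of \cite{GH} leaves open whether the solution is real, except for tetra-regular triangulations. A short argument shows that it always is. Define $t_0\approx0.2017$ by
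\begin{equation}\label{t0}
\frac{\cosh 2t_0}{1+2\cosh2t_0}=\sin\frac{\pi}{9}.
\end{equation}

\begin{theorem}\label{thm:real}
If all $d_i\ge23$, then there is a unique hyperbolic ball packing with $\wt K=0$. It is real, and the flow \eqref{flow} converges to it exponentially fast for all initial data. In particular, every closed orientable 3-manifold has a triangulation on which \eqref{flow} always converges to the real packing $r_i\equiv t_0$.
\end{theorem}

To prove Theorem~\ref{thm:24} we start from the Kuhn triangulation of the 3-torus, which is a union of tetrahelices in each coordinate direction. Reversing the handedness of suitably many parallel helices performs a Dehn surgery and changes no tetra-degree. We then show that such surgeries produce every closed orientable 3-manifold. Reading an Euler class from the triangles of the base is in the spirit of the local formulae of Mn\"ev and Sharygin \cite{MS}. The topological step builds on Lickorish \cite{Li}, Kaplan \cite{Ka} and Birman \cite{Bi}.

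To prove Theorem~\ref{thm:22} we use the Euclidean packing by unit balls. The balls cover all singular edges, and their boundary spheres have area less than $4\pi$. B\"ar's eigenvalue estimate \cite{Ba} on these spheres then makes up for the negative curvature inside the balls in the Lichnerowicz formula. The use of B\"ar's estimate on boundary spheres goes back to Herzlich \cite{H}. We conclude with the enlargeability argument of Gromov and Lawson \cite{GL}, in the form given by the spectral flow method of Vafa and Witten \cite{VW}.

\begin{remark}
We do not know whether Theorem~\ref{thm:24} holds for non-orientable manifolds, and we do not claim a converse to Theorem~\ref{thm:22}.
\end{remark}

The paper is organized as follows. Section~\ref{s:helix} constructs degree-preserving surgeries. Section~\ref{s:rods} shows that they suffice to obtain all closed orientable 3-manifolds. Section~\ref{s:dirac} contains the estimate for the Dirac operator and is independent of the previous two. The main results are proved in Section~\ref{s:proofs}.

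\section{Triangulations built from tetrahelices}\label{s:helix}

\subsection{Circle bundles over triangulated surfaces}
Fix an integer $n\ge4$ and an oriented triangulated surface $\Delta$.

\begin{definition}
A \emph{connection} on $\Delta$ is a function $h$ on oriented edges, with values in $(\frac12+\Z)/n\Z$ and $h(vu)=-h(uv)$, such that for every oriented triangle $uvw$,
\[
h(uv)+h(vw)+h(wu)\equiv f(uvw)\pmod n\quad\text{with}\quad f(uvw)\in\{\tfrac12,-\tfrac12\}.
\]
We call the real 2-cochain $f$ the \emph{flux}. The \emph{sign} of a triangle is the sign of $f$ on its positive orientation.
\end{definition}

We associate with $h$ a simplicial complex $X(\Delta,h)$. Its vertices are the symbols $u_i$, with $u$ a vertex of $\Delta$ and $i\in\Z/n\Z$. The vertex $u_i$ is adjacent to $u_{i\pm1}$, and it is adjacent to $v_j$ if $uv$ is an edge of $\Delta$ and
\[
j-i-h(uv)\equiv\pm\tfrac12\pmod n.
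\]
A simplex is a set of pairwise adjacent vertices whose image under $\pi:u_i\mapsto u$ is a simplex of $\Delta$. Adding an integral coboundary to $h$ merely shifts the numbering in each column $\{u_i\}_i$.

Consider a triangle, and name its vertices so that $f(uvw)=\frac12$. After renumbering we have $h(uv)=h(vw)=h(uw)=\frac12$. Put
\begin{equation}\label{helix}
x_{3i}=w_i,\qquad x_{3i+1}=v_i,\qquad x_{3i+2}=u_i .
\end{equation}
Then $x_a$ and $x_b$ are adjacent exactly when $a-b\equiv\pm1,\pm2,\pm3 \pmod{3n}$. The tetrahedra over $uvw$ are therefore $\{x_a,x_{a+1},x_{a+2},x_{a+3}\}$, $a\in\Z/3n\Z$. They form a closed \emph{tetrahelix}, which is the usual staircase triangulation of the product of the triangle with $\R/n\Z$. Hence $\pi:X(\Delta,h)\to\Delta$ is a circle bundle.

\begin{lemma}\label{lem:local}
Suppose that $\Delta$ is closed and each of its vertices lies in six triangles. Then all tetra-degrees of $X(\Delta,h)$ equal 24, and all edge valences lie in $\{4,5,6\}$. The isomorphism type of the link of $u_i$ depends only on the cyclic sequence of signs around $u$, and is unchanged if all these signs are reversed.
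\end{lemma}
\begin{proof}
A vertex lies in six helices, and in four tetrahedra of each. In a helix, the edges $x_ax_{a+1}$, $x_ax_{a+2}$ and $x_ax_{a+3}$ lie in three, two and one tetrahedra. An edge of the last kind belongs to six helices, and any other edge to two. This gives the degrees and valences.

On the star of $u$, which is a disk, two connections with the same flux differ by a coboundary. The map $i\mapsto i+1$ is an automorphism, and $i\mapsto-i$ replaces $h$ by $-h$. The last assertion follows.
\end{proof}

\subsection{Twisting the Kuhn triangulation}
The \emph{Kuhn triangulation} $\mathcal K_n$ of $\R^3/n\Z^3$ has the tetrahedra
\[
\{p,\ p+e_a,\ p+e_a+e_b,\ p+e_1+e_2+e_3\},\qquad p\in\Z^3/n\Z^3,\quad a\ne b.
\]
Let $\Delta_n$ be the triangulation of $\R^2/n\Z^2$ with edge vectors $(1,0)$, $(0,1)$, $(1,1)$, and let $h_0=\frac12$ on edges directed along these vectors. Projection along $e_3$ identifies $\mathcal K_n$ with $X(\Delta_n,h_0)$. The flux $f_0$ of $h_0$ has opposite signs on adjacent triangles. Since $\mathcal K_n$ is invariant under permutations of the coordinates, the same description holds along $e_1$ and $e_2$.

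Put $q=\lceil\sqrt n\,\rceil$, and let $H\subset\Delta_n$ be the hexagon of combinatorial radius $2q$ about a vertex. It is an embedded disk for large $n$. Let $W=\pi^{-1}(H)\subset\mathcal K_n$. On $\partial W$, let $\mu$ be the class of a meridian of $W$ projecting to the oriented boundary of $H$, and let $\lambda$ be the class of a column.

\begin{proposition}\label{prop:twist}
For large $n$ and each $\sigma=\pm1$ there is a connection $h$ on $\Delta_n$ with the following properties.
\begin{enumerate}
\item $h=h_0$ on $\partial H$ and outside $H$.
\item The signs of $h$ and $h_0$ differ on exactly $n$ triangles, and these are pairwise disjoint.
\item The solid torus $W'=X(H,h)$, whose boundary is $\partial W$, has meridian $\mu-\sigma\lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take the center of $H$ as origin. The interior of $H$ contains the $q^2\ge n$ disjoint unit squares with lower left corners $(2a,2b)$, $0\le a,b<q$. Each has a triangle of either sign. Choose disjoint triangles $\tau_1,\dots,\tau_n$ among these with $f_0(\tau_k)=-\sigma/2$. The integral cochain $\sigma(\sum_k 1_{\tau_k}-n1_{\tau_1})$ has sum zero. Hence it is the coboundary of an integral 1-cochain $c$ vanishing on $\partial H$ and outside $H$. Then $h=h_0+c$ is a connection with flux $f=f_0+\sigma\sum_k1_{\tau_k}$. This proves (1) and (2).

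For any connection define a real 1-cochain $\omega$ on the associated complex as follows. Put $\omega(u_iu_{i+1})=1$, and let $\omega(u_iv_j)\in\{\pm\frac12\}$ be congruent to $j-i-h(uv)$. In the numbering \eqref{helix},
\[
\omega(x_ax_{a+1})=\omega(x_ax_{a+2})=\tfrac12,\qquad\omega(x_ax_{a+3})=1 .
\]
Evaluating on the triangles of a helix gives $\delta\omega=-\pi^*f$. The restriction of $\omega$ to $\partial W$ is a cocycle, it is the same for $h$ and $h_0$, and $\omega(\lambda)=n$.

Let $\mu'$ be a meridian of $W'$ projecting to $\partial H$, so that $\mu'=\mu+k\lambda$ for some $k\in\Z$. A 2-chain in $W'$ bounded by $\mu'$ projects to the fundamental chain of $H$. Thus $\omega(\mu')=-f(H)$, and in the same way $\omega(\mu)=-f_0(H)$. We obtain $kn=f_0(H)-f(H)=-\sigma n$.
\end{proof}

\section{Surgery along rods in the 3-torus}\label{s:rods}

Write $T^3=T^2\times S^1=\R^3/\Z^3$, and call the tori $T^2\times\{t\}$ \emph{levels}. A \emph{rod} is a closed geodesic parallel to a coordinate axis; it is either vertical or horizontal. A \emph{strand} is the graph of a smooth map $S^1\to T^2$, and a \emph{closed pure braid} is a finite disjoint union of strands. Rods and strands have a \emph{flat framing}, given by a constant transverse vector field, which for strands we take to be $\partial_x$. An isotopy through strands preserves the flat framing. Surgery coefficients in $T^3$ refer to this framing: the coefficient $p/q$ means the slope $p\mu+q\lambda$, where $\mu$ is the meridian and $\lambda$ the flat longitude.

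\begin{theorem}\label{thm:rods}
Every closed orientable 3-manifold is obtained from $T^3$ by surgery along finitely many disjoint rods, with all coefficients $\pm1$.
\end{theorem}

We use the standard moves of Kirby calculus \cite{GS}. We also use Lickorish's observation \cite{Li} that $\pm1$ surgery on a curve in a surface, relative to the surface framing, amounts to cutting along the surface and regluing by a Dehn twist of either sign.

Let $Q\subset T^2$ be a small square with sides parallel to the axes, and put $V=Q\times S^1$. When $V$ is regarded as the standard unknotted solid torus in $S^3$, the Seifert framing of a strand in $V$ is its flat framing, because the strand is isotopic through strands to the core.

\subsection{Framed pure braids}
Presentations by even framings and presentations by pure braids are both classical. We need the two properties at once.

\begin{lemma}\label{lem:even}
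Every closed orientable 3-manifold is obtained from $S^3$ by surgery on a closed pure braid in the standard solid torus $V$, with all framings even integers.
\end{lemma}
\begin{proof}
By Kaplan's theorem \cite{Ka}, the manifold is given by surgery on a link with even framings. By Alexander's theorem we may take this link to be a closed braid in $V$. Add a split Hopf link with framings $0,0$, as a closed pure braid with two strands. This does not change the manifold. Call one of these two strands $S$.

\emph{Step 1: splitting the components.} Suppose that a component $K$ of the closed braid meets each level more than once. Choose two points of $K$ on one level. After an isotopy of closed braids near this level, there is a thin slab around it, with rescaled coordinates $(x,y,t)$, $|t|\le\pi/2$, in which the braid is vertical. We may arrange that the two chosen arcs lie over $(\pm1,0)$ and all other arcs lie outside $x^2+y^2\le9$. Replace the two chosen arcs by the half twist
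\[
t\longmapsto(\pm\sin t,\pm\cos t,t).
\]
This splits $K$ into two closed braids $K_1,K_2$, each containing one of the new arcs. Add the boundary $C$ of the rectangle $\{0\}\times[-2,2]\times[-1,1]$, with framing $0$.

The rectangle meets $K_1$ and $K_2$ once each, in opposite directions, and meets no other component. Slide $K_1$ over $K_2$ along the segment joining the two intersection points. Then $C$ becomes a $0$-framed meridian of $K_2$, and the pair $C,K_2$ cancels. The remaining knot is obtained by cutting the two new arcs at the rectangle and rejoining them on each side. It is isotopic to $K$. Its framing is $k_1+k_2+2\operatorname{lk}(K_1,K_2)$, where $k_a$ is the framing of $K_a$. Hence we can choose $k_2=0$ and $k_1$ even so that the surgered manifold is unchanged.

Repeat this operation, using disjoint slabs. It preserves the number of points of the braid on a level and increases the number of braid components. So we arrive at a closed pure braid with even framings, together with one $0$-framed rectangle $C$ in each slab.

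\emph{Step 2: turning rectangles into strands.} The strand $S$ is vertical in every slab. Take a parallel copy $S'$ of $S$, given by its framing, which is also a strand and vertical in every slab. Given a rectangle $C$, choose a path $\gamma$ in $Q$ from $(0,-2)$ to the position of $S'$, otherwise avoiding the projection of the part of the link in that slab. Slide $C$ over $S$ along the band $\gamma\times[-1,1]$.

The new curve climbs along $S'$ to height $-1$, follows $\gamma$ and the bottom side of $C$, climbs the opposite vertical side, returns along the top side and $\gamma$, and continues up $S'$. Its height never decreases and it goes around $S^1$ once. A small perturbation makes it a strand. Handle slides keep all framings even. Doing this for each rectangle, with successively closer copies $S'$, proves the lemma.
\end{proof}

\begin{lemma}\label{lem:odd}
Let $k$ be an odd integer. Surgery with coefficient $k$ on the core of $V$ is equivalent, relative to $\partial V$, to surgery on a closed pure braid in $V$ with all coefficients $\pm1$.
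\end{lemma}
\begin{proof}
Let $\mathcal S$ be the set of coefficients on the core that can be realized in this way. It contains $\pm1$. We claim that if $j\in\Z$, $\epsilon=\pm1$ and $j+\epsilon,\,s\in\mathcal S$, then $s'\in\mathcal S$, where
\begin{equation}\label{slope}
\frac1{s'-j}=\frac1{s-j}+\epsilon .
\end{equation}

Let $K$ be a strand of slope $j\mu+\lambda$ on a torus concentric with the core. This torus gives $K$ the framing $j$. So surgery on $K$ with coefficient $j+\epsilon$ reglues the torus by a Dehn twist along $K$. Combined with $s$-surgery on the core, it is equivalent to surgery on the core along the image of the slope $s$ under this twist. When $s=\infty$ that image is $j+\epsilon$, since $K$ is isotopic through strands to the core. This determines the sign of the twist and gives \eqref{slope}. Now replace each of the two surgeries by a braid in a thin neighborhood of the corresponding strand. We identify these neighborhoods with $V$ by horizontal translations and a scaling, which preserves flat framings. The claim follows.

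Suppose that $m$ is even and $m\pm1\in\mathcal S$. The claim with $(j,\epsilon,s)=(m+2,-1,m+1)$ gives $m+\frac32\in\mathcal S$. With $(j,\epsilon,s)=(m,-1,m+\frac32)$ it then gives $m-3\in\mathcal S$. Symmetrically, $m-\frac32$ and $m+3$ lie in $\mathcal S$. By induction $\mathcal S$ contains all odd integers.
\end{proof}

\subsection{Straightening a braid}
Let $p_l=(x_l,y_l)$, $1\le l\le m$, be distinct points in order along a diagonal of $Q$. Call a pure braid $\beta$ in a slab $T^2\times I$, based at these points, \emph{realizable} if the following holds. There are disjoint horizontal rods in the slab, missing the segments $\{p_l\}\times I$, such that suitable $\pm1$ surgeries on them give back $T^2\times I$, by a diffeomorphism that is the identity on the boundary and carries these segments to $\beta$, preserving flat framings. This property depends only on the class of $\beta$ in the pure braid group of $T^2$.

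\begin{lemma}\label{lem:straight}
Every pure braid contained in $Q\times I$ is realizable.
\end{lemma}
\begin{proof}
Stacking slabs shows that products of realizable braids are realizable. Let $X_i$ be the braid that moves $p_i$ once around $T^2$ in the $x$-direction, and let $Y_j$ move $p_j$ once around in the $y$-direction.

Choose a bump function $b(y)$ equal to $\pm1$ near $y_i$ and supported in a short interval containing no other $y_l$. Put $\phi_t(x,y)=(x+tb(y),y)$ for $t\in[0,1]$. Then $\phi_1$ is the identity near every $p_l$. It is a product of two opposite Dehn twists along circles parallel to the $x$-axis, so regluing a level by $\phi_1$ is a surgery on two horizontal rods. Applying $(p,t)\mapsto(\phi_t(p),t)$ below this level identifies the reglued slab with $T^2\times I$ and carries the vertical segments to $X_i^{\pm1}$. Each $\phi_t$ is a translation near every $p_l$, so flat framings are preserved. Thus $X_i^{\pm1}$ is realizable, and likewise $Y_j^{\pm1}$.

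For $i<j$, move $p_i$ to $p_i+(u,0)$ and $p_j$ to $p_j+(0,v)$, keeping the other points fixed. As $(u,v)$ ranges over a torus, there is exactly one collision, when both points are at $(x_j,y_i)$. The fundamental group of the punctured parameter torus is generated by the two coordinate circles, which give $X_i$ and $Y_j$. Consider the loop that goes straight from $(0,0)$ towards the puncture, circles it and returns. It gives the full twist of $p_i$ and $p_j$ about the arc through the corner $(x_j,y_i)$. This arc lies in $Q$ on one side of the diagonal, so the twist is Artin's generator $A_{ij}$ or its inverse. Hence all $A_{ij}^{\pm1}$ are realizable, and they generate the pure braid group of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rods}]
Let $a,b\subset T^2$ be circles parallel to the two axes and disjoint from $Q$, and let $t_a,t_b$ be the Dehn twists along them. Surgery on ten horizontal rods with coefficients $\pm1$ turns $T^3$ into the mapping torus $N$ of $(t_at_b)^{-5}$. It still contains $V$.

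On the one-holed torus $T^2\setminus\operatorname{int}Q$ we have the chain relation $(t_at_b)^6=t_{\partial}$, where $t_\partial$ is the boundary twist \cite{FM}. Thus $(t_at_b)^{-5}=t_at_bt_\partial^{-1}$. The open book with monodromy $t_at_b$ is $S^3$, with a trefoil as binding, and the factor $t_\partial^{-1}$ changes the filling slope by $\pm\mu$. Therefore, for some $\sigma=\pm1$, surgery with coefficient $\sigma$ on the core $Z$ of $V$ turns $N$ into $S^3$.

Let $U\subset V$ be a strand of slope $\sigma\mu+\lambda$ on a torus concentric with $Z$. After the surgery on $Z$, it bounds a meridian disk of the solid torus inside this torus. So $U$ is an unknot in $S^3$, and its Seifert framing is the torus framing, which differs from the flat framing by $\sigma$.

Identify a thin neighborhood of $U$ with the standard solid torus of $S^3$, preserving levels and using the Seifert framing. Put in it the braid that Lemma~\ref{lem:even} provides for the given manifold $M$. Together with $Z$ we obtain a closed pure braid in $V$, surgery on which turns $N$ into $M$. All its coefficients are odd with respect to the flat framing. By Lemma~\ref{lem:odd} we may replace it by a closed pure braid in $V$ with all coefficients $\pm1$.

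After an isotopy, this braid is vertical over points on the diagonal of $Q$, except in a slab that misses the ten rods. Lemma~\ref{lem:straight} replaces it by vertical rods with the same coefficients, at the cost of further $\pm1$ surgeries on horizontal rods.
\end{proof}

\section{Ball packings and the Dirac operator}\label{s:dirac}

In this section $M$ is orientable and all $d_i\le22$. Let $N$ be the double of the complement of small open balls around the vertices. Thus
\begin{equation}\label{double}
N\cong M\,\#\,(-M)\,\#\,(|\T_0|-1)(S^2\times S^1).
\end{equation}

\begin{theorem}\label{thm:gap}
There are a smooth Riemannian metric $g$ on $N$ and a constant $c>0$ such that, on every finite cover of $(N,g)$ with any spin structure, the Dirac operator satisfies
\[
\|\Dir\psi\|_{L^2}\ge c\,\|\psi\|_{L^2}\qquad\text{for all smooth spinors }\psi .
\]
\end{theorem}

Below, $C$ denotes constants that depend only on $\T$. They are independent of the cover and of the smoothing parameter $\eta\in(0,1)$.

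\subsection{Smoothing the packing metric}
Let $g_0$ be the metric of the Euclidean packing $r_i\equiv1$. Every tetrahedron is regular with edge length 2, and so has height greater than 1. Hence the unit ball $B_i$ about the vertex $i$ is the cone over a piecewise spherical 2-sphere $\Sigma_i$ of area $d_i\alpha$. The balls have disjoint interiors, touch at the midpoints of the edges, and cover all edges. Let $\Omega$ be the complement of their interiors.

Put $\kappa=1/300$. Since $22\alpha<12.13$, we have
\begin{equation}\label{slack}
22\alpha<\frac{4\pi}{(1+4\kappa)^2}.
\end{equation}
This is where the bound on the degrees is used.

Near an edge $e$ with total angle $\Theta_e$, take cylindrical coordinates $s\ge0$, $\theta\in\R/\Theta_e\Z$, $z\in(-1,1)$, in which $g_0=ds^2+dz^2+s^2d\theta^2$. For $\delta\le1/10$, the spindles $S_e=\{s\le\delta(1-|z|)\}$ are pairwise disjoint, and $S_e$ meets only the balls at the two ends of $e$.

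Choose a smooth function $\chi:[0,\infty)\to[0,1]$ and $\delta'\in(0,\delta)$ with
\[
\chi=1\ \text{on }[0,\delta'],\qquad\chi=0\ \text{on }[\delta,\infty),\qquad x|\chi'(x)|+x^2|\chi''(x)|\le\eta .
\]
A slowly varying function of $\log x$ has these properties. Put $\varepsilon=\delta'^2/8$, and choose a smooth concave function $w$ on $(-1,1)$ with $w(z)=1-|z|$ for $|z|\ge\varepsilon$. Then $w\le1-|z|$, $|w'|\le1$ and $\int|w''|=2$. On $S_e$ define
\begin{equation}\label{metric}
g=ds^2+dz^2+s^2e^{2a}d\theta^2,\qquad a(s,z)=\chi\Big(\frac{s}{w(z)}\Big)\log\frac{2\pi}{\Theta_e},
\end{equation}
and put $g=g_0$ outside the spindles. Near each open edge, $g$ is flat with total angle $2\pi$. So $g$ is a smooth metric on $M\setminus\T_0$, and $C^{-1}g_0\le g\le Cg_0$.

\begin{lemma}\label{lem:cone}
On $B_i$ we have $g=d\rho^2+\rho^2\gamma_i$, where $\rho$ is the distance to $i$ and $\gamma_i$ is a smooth metric on $\Sigma_i$ of area at most $d_i\alpha+C\delta^2$.
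\end{lemma}
\begin{proof}
At a point of $B_i\cap S_e$ with $|z|<\varepsilon$ we have $s^2\le2|z|$, hence $s\le\delta'/2$. There $\chi(s/w)=\chi(s/(1-|z|))=1$. So $w$ may be replaced by $1-|z|$ on all of $B_i\cap S_e$. In the coordinates $s=\rho\sin\vartheta$, $1-|z|=\rho\cos\vartheta$, the function $a$ then depends only on $\vartheta$, and
\[
g=d\rho^2+\rho^2\big(d\vartheta^2+e^{2a}\sin^2\vartheta\,d\theta^2\big).
\]
The area form of $\Sigma_i$ has been changed only on the caps $\tan\vartheta\le\delta$, and by a bounded factor.
\end{proof}

By \eqref{slack} we can fix $\delta$, independently of $\eta$, so that each $\gamma_i$ has area at most $4\pi/(1+4\kappa)^2$. B\"ar's theorem \cite{Ba} states that for any Riemannian metric on $S^2$, every Dirac eigenvalue satisfies $\lambda^2\cdot\mathrm{Area}\ge4\pi$. Hence
\begin{equation}\label{baer}
|\lambda|\ge1+4\kappa\quad\text{for every Dirac eigenvalue $\lambda$ of }(\Sigma_i,\gamma_i).
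\end{equation}

Now realize $N$ as two copies of $\Omega$ together with one \emph{neck} $\Sigma_i\times[-2,2]$ for each vertex, attached to the two copies of $\partial B_i$. Give the neck the metric
\[
g=\varrho(t)^2(dt^2+\gamma_i),
\]
where $\varrho$ is smooth, $0<\varrho\le1$, and $\varrho(t)=e^{|t|-2}$ for $|t|\ge1$. By Lemma~\ref{lem:cone}, each end of the neck is isometric to an outer shell of $B_i$. Thus $g$ is a smooth metric on $N$. We write $R$ for its scalar curvature.

Fix a finite cover $N'$ of $N$, a spin structure and a smooth spinor $\psi$ on $N'$. Necks are simply connected, so they lift isometrically. Let $\Omega'\subset N'$ be the preimage of the two copies of $\Omega$, and let $\Sigma'$ be the union of the boundary spheres of all necks in $N'$.

\subsection{Estimates on the necks}
The scalar curvature of a neck is very negative in places. The next lemma holds regardless.

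\begin{lemma}\label{lem:neck}
For every neck $P\subset N'$,
\[
\int_P\Big(|\nabla\psi|^2+\frac R4|\psi|^2\Big)\ \ge\ \kappa\int_{\partial P}|\psi|^2+\kappa\int_P|\psi|^2-4\int_P|\Dir\psi|^2 .
\]
\end{lemma}
\begin{proof}
The Dirac operator of the product metric $dt^2+\gamma_i$ has the form $\Dir_0=\partial_t\cdot(\partial_t-A)$. Here the dot is Clifford multiplication, and $A$ is, up to sign, the Dirac operator of $(\Sigma_i,\gamma_i)$. Identify the spinor bundles of the two conformal metrics as usual \cite{LM}, and put $\varphi=\varrho\psi$. Then $\Dir\psi=\varrho^{-2}\Dir_0\varphi$, and covariant differentiation along $\partial_t$ is the same for both metrics. Since $\varrho\le1$,
\begin{equation}\label{conf}
\int_P|\Dir\psi|^2\,dv_g\ge\int_P|\Dir_0\varphi|^2\,dt\,dv_{\gamma_i},\qquad
\int_P|\psi|^2\,dv_g\le\int_P|\varphi|^2\,dt\,dv_{\gamma_i}.
\end{equation}
With $\nu$ the outward unit normal, the Lichnerowicz formula gives
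\[
\int_P\Big(|\nabla\psi|^2+\frac R4|\psi|^2-|\Dir\psi|^2\Big)=\int_{\partial P}\operatorname{Re}\langle\nabla_\nu\psi+\nu\cdot\Dir\psi,\psi\rangle .
\]
At $t=\pm2$ we have $\varrho=1$ and $\varrho'=\pm1$. So there $\psi=\varphi$ and
\[
\nabla_\nu\psi+\nu\cdot\Dir\psi=(\pm A-1)\varphi .
\]

Expand $\varphi$ in an orthonormal basis of eigenspinors of $A$. Let $u(t)$ be a coefficient belonging to the eigenvalue $\lambda$. Its contributions to the boundary integral and to $\int|\Dir_0\varphi|^2$ are
\[
B=(\lambda-1)|u(2)|^2-(\lambda+1)|u(-2)|^2,\qquad E=\int_{-2}^2|u'-\lambda u|^2dt .
\]
By \eqref{conf}, it suffices to prove
\begin{equation}\label{mode}
B-\kappa\Big(|u(2)|^2+|u(-2)|^2+\int_{-2}^2|u|^2dt\Big)\ge-4E .
\end{equation}
Replacing $t$ by $-t$ if necessary, we may assume by \eqref{baer} that $\lambda\ge1+4\kappa$. We have
\[
u(t)=e^{\lambda(t-2)}u(2)-\int_t^2e^{\lambda(t-\tau)}(u'-\lambda u)(\tau)\,d\tau .
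\]
The Cauchy--Schwarz and Young inequalities give
\[
|u(-2)|^2\le2e^{-8\lambda}|u(2)|^2+\frac E\lambda,\qquad\int_{-2}^2|u|^2dt\le|u(2)|^2+2E .
\]
Since $\lambda-1-2\kappa\ge2\kappa$ and $\lambda+1+\kappa\le3\lambda$, the left side of \eqref{mode} is at least
\[
(2\kappa-6\lambda e^{-8\lambda})|u(2)|^2-(3+2\kappa)E .
\]
Finally, $3\lambda e^{-8\lambda}\le3e^{-8}<\kappa$. This proves \eqref{mode}.
\end{proof}

\subsection{Estimates between the balls}
At distance $s$ from an edge, the gap between the two tangent balls has width of order $s^2$. This cancels the factor $s^{-2}$ in the curvature created by the smoothing. Put
\[
J=\int_{\Sigma'}|\psi|^2+\int_{\Omega'}|\nabla\psi|^2 .
\]

\begin{lemma}\label{lem:gaps}
We have $\int_{\Omega'}|R|\,|\psi|^2\le C\eta J$ and $\int_{\Omega'}|\psi|^2\le CJ$.
\end{lemma}
\begin{proof}
On a segment $I\subset\Omega'$ of bounded length with an endpoint $p\in\Sigma'$,
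\begin{equation}\label{trace}
\sup_I|\psi|^2\le2|\psi(p)|^2+C\int_I|\nabla\psi|^2 .
\end{equation}

The metric is flat on $\Omega$ outside the spindles. The set $\Omega\cap S_e$ is covered by the segments
\[
I_{s,\theta}=\{(s,\theta,z):|z|\le1-\sqrt{1-s^2}\},\qquad s\le\delta .
\]
They lie in $\Omega$, have their endpoints on the two adjacent spheres, and have length at most $2s^2$. Segments belonging to different edges are disjoint. The scalar curvature of \eqref{metric} is
\[
R=-2\Big(a_{ss}+a_{zz}+a_s^2+a_z^2+\frac2s\,a_s\Big).
\]
On the segments $w\ge\frac12$, so the choice of $\chi$ gives
\[
s|a_s|+s^2|a_{ss}|+|a_z|\le C\eta,\qquad|a_{zz}|\le C\eta\,(1+|w''|).
\]
Hence $|R|\le C\eta\,(s^{-2}+|w''(z)|)$, and $\int_{I_{s,\theta}}|R|\,dz\le C\eta$. Multiply this by \eqref{trace} and integrate against $s\,ds\,d\theta$. The volume form is uniformly comparable to $s\,ds\,d\theta\,dz$, and the area form of the spheres to $s\,ds\,d\theta$. Summing over all edges of the cover gives the first inequality.

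For the second, divide each tetrahedron into the four convex regions of points nearest to each vertex in the metric $g_0$. The part of $\Omega$ in such a region is filled by radial segments that start on the unit sphere about that vertex and stay in $1\le\rho\le\sqrt{3/2}$. Integrate \eqref{trace} over these segments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
On the closed manifold $N'$ we have $\int|\Dir\psi|^2=\int(|\nabla\psi|^2+\frac R4|\psi|^2)$. Split the right side into the integrals over $\Omega'$ and over the necks. Lemmas~\ref{lem:neck} and~\ref{lem:gaps} give
\[
5\int_{N'}|\Dir\psi|^2\ge(\kappa-C\eta)J+\kappa\int_{N'\setminus\Omega'}|\psi|^2 .
\]
Fix $\eta$ with $C\eta\le\kappa/2$. The second inequality of Lemma~\ref{lem:gaps} completes the proof.
\end{proof}

\section{Proofs of main theorems}\label{s:proofs}

\subsection{Triangulations with tetra-degree 24}

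\begin{proof}[Proof of Theorem~\ref{thm:24}]
Present $M$ by surgery on rods as in Theorem~\ref{thm:rods}, and rescale $T^3$ to $\R^3/n\Z^3$. The distances between the rods grow linearly in $n$. For large $n$, translate each rod by at most 1 so that it becomes a column of $\mathcal K_n$. Surround it by the solid torus $W$ of Proposition~\ref{prop:twist}, taken in the direction of that rod. These solid tori have radius $O(\sqrt n)$, so they are pairwise disjoint for large $n$.

Replace each $W$ by $W'$, choosing the sign according to the surgery coefficient. A column on $\partial W$ is the flat longitude, so the resulting manifold is $M$. The hexagon $H$ has no interior edge with both ends on $\partial H$. Therefore a simplex of $W'$ with all its vertices on $\partial W'$ lies in $\partial W'$, and the result is a simplicial complex. It has the same $n^3$ vertices as $\mathcal K_n$.

The star of a vertex is affected by at most one replacement. So it is a vertex star of $X(\Delta_n,h_0)$ or of some $X(\Delta_n,h)$ from Proposition~\ref{prop:twist}. Lemma~\ref{lem:local} gives the tetra-degrees and the edge valences. The triangles whose sign was changed are disjoint. Hence, up to rotation and reversal of all signs, the sequence around a vertex of $\Delta_n$ is $(+,-,+,-,+,-)$ or $(+,+,+,-,+,-)$. Thus only two links occur.
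\end{proof}

\subsection{Triangulations with tetra-degrees at most 22}
A closed oriented Riemannian 3-manifold is \emph{compactly enlargeable} if, for every $\epsilon>0$, some finite cover has a smooth $\epsilon$-Lipschitz map of nonzero degree to the unit 3-sphere. This property does not depend on the metric. We use the following consequence of \cite{GL} and of geometrization; see Kotschick and Neofytidis \cite{KN}.

\begin{theorem}\label{thm:KN}
A closed orientable 3-manifold with an aspherical prime summand is compactly enlargeable. One with no such summand is a connected sum of spherical space forms and copies of $S^2\times S^1$, and these are exactly the ones that admit positive scalar curvature.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:22}]
Suppose that $M$ has an aspherical prime summand. By \eqref{double} so does $N$, which is therefore compactly enlargeable. Give $N$ the metric of Theorem~\ref{thm:gap}. Let $u:N'\to S^3=SU(2)$ be an $\epsilon$-Lipschitz map of nonzero degree on a finite cover. Orientable 3-manifolds are spin, so we may choose a spin structure on $N'$.

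On spinors with values in $\mathbb C^2$, consider the self-adjoint operators
\[
\Dir_t=(1-t)\Dir+t\,u^{-1}\Dir u,\qquad t\in[0,1].
\]
The difference $\Dir_t-\Dir$ is Clifford multiplication by $t\,u^{-1}du$. Its norm is at most $C_0\epsilon$ for an absolute constant $C_0$. By the index theorem, the spectral flow of this family is $\pm\deg u\ne0$; see \cite{APS,VW}. Hence $\Dir_t\psi=0$ for some $t$ and some $\psi\ne0$. Then $\|\Dir\psi\|_{L^2}\le C_0\epsilon\|\psi\|_{L^2}$. For $C_0\epsilon<c$ this contradicts Theorem~\ref{thm:gap}, applied to the two components of $\psi$.

So $M$ has no aspherical prime summand, and Theorem~\ref{thm:KN} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
The upper bound is Theorem~\ref{thm:24}. If $M$ has an aspherical prime summand, then by Theorem~\ref{thm:22} every triangulation has a vertex with $d_i>22$. Since $d_i$ is even, $d_i\ge24$.
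\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:15}]
In a triangulation with at most 14 vertices, each vertex has at most 13 neighbors, so all $d_i\le22$. This bound passes to the orientation cover. By Theorem~\ref{thm:22} the manifold is not aspherical. The triangulation of \cite{KL} shows that 15 vertices suffice for $T^3$.
\end{proof}

\begin{remark}
For $M=T^3$, the manifold $N$ has a map of degree one to $T^3$, so it is compactly enlargeable for elementary reasons. Thus neither the optimality of 24 nor the statement about the 3-torus depends on geometrization.
\end{remark}

\subsection{Real ball packings of zero curvature}
Let $\alpha(t)$ be the solid angle of the regular hyperbolic tetrahedron of edge length $2t$. We use the following facts from \cite[Section 2]{GH}.
\begin{enumerate}
\item[(a)] The function $\alpha(t)=3\arccos\frac{\cosh2t}{1+2\cosh2t}-\pi$ is strictly decreasing.
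\item[(b)] If $r_i$ is the least radius in a real or virtual tetrahedron, then the extended solid angle at $i$ is at least $\alpha(r_i)$.
\item[(c)] With $y_i=\coth r_i$, the vertices of a virtual tetrahedron can be labeled so that
\[
y_i\ge y_j+y_k+y_l+2\sqrt{y_jy_k+y_ky_l+y_ly_j+1}.
\]
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
By \cite[Theorem 1.3]{GH} there is a packing $\br$ with $\wt K=0$. Let $i$ be a vertex of least radius. By parity $d_i\ge24$, so (b) gives $24\,\alpha(r_i)\le4\pi$. By \eqref{t0} we have $\alpha(t_0)=\pi/6$. Hence, by (a), all radii are at least $t_0$.

Put $c_0=\sin(\pi/9)>0.34$. Then
\[
\coth^2t_0=\frac{\cosh2t_0+1}{\cosh2t_0-1}=\frac{1-c_0}{3c_0-1}<33 ,
\]
so $1<y_j<7$ at every vertex $j$. But (c) would force $y_j>7$ at some vertex of a virtual tetrahedron. Therefore $\br$ is real.

Ge and Hua proved that a real solution is the only solution of $\wt K=0$, and that when all $d_i\ge23$ the flow converges to it exponentially fast from any initial data \cite[Theorem 1.3 and Remark 1.4]{GH}. This gives the first two assertions. On the triangulation of Theorem~\ref{thm:24}, the packing $r_i\equiv t_0$ has $K_i=4\pi-24\,\alpha(t_0)=0$, which gives the last one.
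\end{proof}

\end{document}
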